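\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Rigidity and equidistribution from a single scale]
{Measure rigidity and equidistribution for $\times a\,\times b$ from a single scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a,b\ge2$ be coprime. We prove that a $\times a\,\times b$ invariant
measure which has positive dimension at one small scale is close to Lebesgue
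measure, however small the dimension is. The effective Rudolph--Johnson theorem
gives only a Lebesgue part whose mass is that dimension. It follows that
Rudolph's theorem extends into zero entropy: exponential growth of covering
numbers can be replaced by a subexponential rate depending only on $a$ and $b$.
It also follows that all but $Q^{o(1)}$ periodic points with denominator at most
$Q$ have nearly equidistributed orbits. We also prove a Host-type theorem
without invariance: for every exact dimensional measure of positive dimension,
almost every $\times a\,\times b$ orbit equidistributes. The proof combines the
subspace theorem with a submartingale on the Sierpi\'nski gasket.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definitions and notation}

Throughout, $a,b\ge2$ are fixed coprime integers, and all constants may depend
on them. Logarithms are to base $2$. Let $\T=\R/\Z\cong[0,1)$, let $\lambda$ be
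Lebesgue measure, and let $\|x\|$ be the distance from $x$ to the nearest
integer. Put $T_ux=ux\bmod1$. Measures are Borel probability measures on $\T$,
and $\|\mu-\nu\|$ is their total variation distance. The words \emph{invariant}
and \emph{ergodic} refer to the joint action of $T_a$ and $T_b$ unless a single
map is named.

The \emph{discrepancy} of $\mu$ is $\disc(\mu)=\sup_I|\mu(I)-\lambda(I)|$, where
$I$ runs over all arcs. An \emph{$n$-arc} is an arc $[k2^{-n},(k+1)2^{-n})$. The
\emph{covering number} $N_\mu(n,\eta)$ is the least number of $n$-arcs with
total $\mu$-measure at least $1-\eta$.

Let $x|n$ be the word formed by the first $n$ binary digits of $x$, and let
$C(w)$ be the Kolmogorov complexity of a binary word $w$. We write
\[
C_n(x)=C(x|n),\qquad D_n(x)=\min\{1,C_n(x)/n\}.
\]
One may think of $D_n(x)$ as the dimension of the point $x$ at scale $2^{-n}$.

\subsection{Background}

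Furstenberg's conjecture, which grew out of \cite{Fu}, predicts that an ergodic
invariant measure is either $\lambda$ or carried by a finite orbit. Rudolph
\cite{Ru} proved it for measures of positive entropy, and Johnson \cite{Jo}
weakened coprimality to multiplicative independence. Host \cite{Ho} found a
pointwise form of the theorem. Hochman and Shmerkin \cite{HS} extended it to
independent pairs and to Pisot bases, and Fishbein \cite{Fi} obtained rigidity
for $\beta$-maps with specification. All of these results assume positive
entropy. Without that assumption, Hochman \cite{Hoc} recently showed that
typical points of a non-atomic $T_a$-ergodic measure have dense $T_b$-orbits,
and he notes that nothing is known about measure rigidity in entropy zero.

In terms of covering numbers, Rudolph's theorem says that an ergodic invariant
$\mu\ne\lambda$ satisfies $N_\mu(n,\eta)=2^{o(n)}$ for every $\eta>0$. It says
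nothing about the $o(n)$, which could be arbitrarily close to linear. In the
spirit of slow entropy \cite{KT}, a first step into entropy zero is the
following.

\begin{problem}\label{pr:rigid}
Is there a sequence $\varepsilon_n\to0$, independent of $\mu$, such that every
ergodic invariant $\mu\neq\lambda$ satisfies
$N_\mu(n,\eta)\le2^{\varepsilon_nn}$ for each $\eta>0$ and all large $n$?
\end{problem}

The entropy method has a second limitation. Suppose that invariant measures
$\mu_i$ satisfy
\begin{equation}\label{eq:frostman}
\mu_i(I)\le r_i^{\rho}\quad\text{for every arc $I$ of length $r_i$},
\end{equation}
where $r_i\to0$ and $\rho>0$ is fixed. Then every limit of the $\mu_i$ dominates
$\rho\lambda$. Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} proved
this with a rate; see also the recent work of Burton and Juschenko \cite{BJ}.
These arguments do not control the remaining mass $1-\rho$. The same gap between
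a Haar component and equidistribution appears for periodic torus orbits in
\cite{ELMV}. When $\mu_i$ is uniform on one coset of a subgroup of
$(\Z/q\Z)^\times$ of order at least $q^\rho$, the gap is closed by sum-product
estimates \cite{BGK,Bo}. These use invariance under the whole subgroup.

\begin{problem}\label{pr:equi}
Does \eqref{eq:frostman} force invariant measures to converge to $\lambda$?
\end{problem}

We answer both questions positively.

\subsection{Results}

Our main theorem says that the part of an invariant measure which is not close
to Lebesgue lies in a small set, and that this set is the same for all invariant
measures.

\begin{thm}\label{thm:main}
There are a sequence $\varepsilon_n\to0$ and sets $E_n\subset\T$, each a union
of at most $2^{\varepsilon_nn}$ $n$-arcs, such that
\[
\mu(I)\ge\bigl(1-\mu(E_n)\bigr)\lambda(I)-\varepsilon_n
\]
for every invariant measure $\mu$, every arc $I$ and every $n$. In particular,
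$\disc(\mu)\le\mu(E_n)+\varepsilon_n$.
\end{thm}

\begin{cor}\label{cor:rigid}
Every singular invariant measure satisfies $\mu(E_n)\to1$. Hence an ergodic
invariant measure equals $\lambda$ as soon as
$N_\mu(n,\eta)>2^{\varepsilon_nn}$ for some $\eta>0$ and infinitely many $n$.
\end{cor}

\begin{cor}\label{cor:equi}
Invariant measures satisfying \eqref{eq:frostman} converge to $\lambda$.
\end{cor}

The periodic points of the action are the rationals whose denominators are
coprime to $ab$. The number of them with denominator at most $Q$ is of order
$Q^2$. One expects all long periodic orbits to equidistribute, and we obtain
this up to a subpolynomial number of exceptions.

\begin{cor}\label{cor:periodic}
Fix $\eta>0$. Among the periodic points with denominator at most $Q$, at most
$Q^{o(1)}$ lie on an orbit whose uniform measure has discrepancy greater than
$\eta$.
\end{cor}

Our second theorem is pointwise, like Host's. It concerns the orbit under both
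maps, and the measure need not be invariant under either of them.

\begin{thm}\label{thm:pointwise}
Let $\mu$ be a measure whose local dimension
$\alpha(x)=\lim_{r\to0}\log\mu(B(x,r))/\log r$ exists and is positive for
$\mu$-a.e.\ $x$. Then for $\mu$-a.e.\ $x$,
\[
\frac1{N^2}\sum_{0\le i,j<N}\delta_{a^ib^jx}\xrightarrow{\ w-*\ }\lambda.
\]
\end{thm}

Both theorems are deduced from a statement about almost invariant measures.

\begin{thm}\label{thm:core}
Suppose that $\nu_i\to\nu$ weak-$*$, that $n_i\to\infty$, and that
\[
n_i\bigl(\|T_a\nu_i-\nu_i\|+\|T_b\nu_i-\nu_i\|\bigr)\to0.
\]
Let $0<\varepsilon\le1$ and $p=\limsup_i\nu_i\{D_{n_i}\ge\varepsilon\}$. Then
$\nu\ge p\lambda$.
\end{thm}

The task is to carry positive dimension from the scale $2^{-n_i}$ down to a
bounded scale, where Rudolph's theorem applies. Subadditivity carries the
\emph{mean} of the dimension, but the dimension could concentrate on a set of
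small measure along the way. We rule this out in three steps.
\begin{enumerate}
\item If $A$ and $B$ are powers of $a$ and $b$ close to $2^s$, then $s$ digits
of any two of $x,Ax,Bx$ essentially determine $2s$ digits of $x$. This is an
arithmetic form of Ledrappier's three-dot rule \cite{Le}. Passing repeatedly to
a random one of the three points turns the dimension into a submartingale whose
expected total variation is bounded.
\item Arrange the points $A^{z_1}B^{z_2}x$, $z_1+z_2<n$, in a triangle. By the
subspace theorem, $s$ digits of any $n$ of them in general position determine
$ns$ digits of $x$ up to $2^{o(s)}$ choices. So we may describe $x$ by using the
points of \emph{lowest} dimension.
\item The second step holds only for bounded $n$, and its error cannot be summed
over all scales. A combinatorial inequality, together with the first step,
bounds the loss at each scale by a small multiple of the drift of the
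submartingale. The total drift is bounded.
\end{enumerate}

Several tools are borrowed. The $S$-unit theorem was used for actions of this
kind by Schmidt and Ward \cite{SW}, to prove mixing of all orders. ``General
position'' is independence in a matroid of Ardila and Billey \cite{AB}. The use
of Kolmogorov complexity as a pointwise version of entropy or dimension is
familiar from \cite{Br,LL}.

We do not prove Furstenberg's conjecture, and our argument needs coprimality.
The sequence $\varepsilon_n$ is ineffective. In Section \ref{sec:explore} we
show that Corollary \ref{cor:equi} contains the coprime case of a theorem of
Bugeaud, Corvaja and Zannier, whose proof is ineffective for the same reason.

\section{Preliminaries}

\subsection{Complexity}

We need only two standard facts \cite{LV}.
\begin{itemize}
\item[(C1)] $C(w)\le|w|+O(1)$, and fewer than $2^{t+1}$ words satisfy
$C(w)\le t$.
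\item[(C2)] If a fixed algorithm computes $w$ from words $w_1,\dots,w_r$ of
length at most $n$, where $n\ge2$, then $C(w)\le\sum_iC(w_i)+O_r(\log n)$.
\end{itemize}
In particular $C_n\le nD_n+O(1)$, and $C_n\le C_{n'}+O(\log n')$ for $n\le n'$.
Also $C_n(x)=C_n(y)+O(\log n)$ when $\|x-y\|\le2^{-n}$.

\begin{lem}\label{lem:decode}
Let $2\le s\le t\le Rs$, $n\le Rs$ and $r\le R$ be positive integers. Let
$u,u_1,\dots,u_r$ have the form $a^ib^j$ with $0\le i,j\le Rs$. Suppose that for
all $y\in\T$,
\[
\max_k\|u_ky\|\le2^{-t}\quad\Longrightarrow\quad\|uy\|\le R2^{-n}.
\]
Then $C_n(ux)\le\sum_kC_s(u_kx)+r(t-s)+O_R(\log s)$ for all $x\in\T$.
\end{lem}

\begin{proof}
Give an algorithm the words $(u_kx)|s$, the next $t-s$ digits of each $u_kx$,
and $O_R(\log s)$ bits specifying $s,t,n$ and the exponents. The set of $x'$
with $(u_kx')|t=(u_kx)|t$ for all $k$ is a non-empty finite union of half-open
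intervals with rational endpoints. So the algorithm can find a rational $x'$ in
it. By hypothesis $\|ux-ux'\|\le R2^{-n}$, and $O_R(1)$ further bits single out
$(ux)|n$. Now apply (C1) and (C2).
\end{proof}

\subsection{Entropy theory}

\begin{thm}[Rudolph \cite{Ru}]\label{thm:rudolph}
An ergodic invariant measure with positive entropy under $T_a$ equals $\lambda$.
\end{thm}

\begin{lem}\label{lem:bottom}
Let $\nu$ be invariant, $\theta>0$ and $p=\limsup_s\nu\{D_s\ge\theta\}$. Then
$\nu\ge p\lambda$.
\end{lem}

\begin{proof}
By the ergodic decomposition and Theorem \ref{thm:rudolph},
$\nu=c\lambda+(1-c)\nu_0$, where $\nu_0$ is invariant and has zero entropy under
$T_a$. It suffices to show that $\int D_s\,d\nu_0\to0$, for then $p\le c$.

Let $H_r$ be the $\nu_0$-entropy of the partition into $a^r$ equal intervals
$J$. By Kraft's inequality these intervals have a prefix-free binary code with
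lengths $\lceil-\log\frac12(\nu_0(J)+a^{-r})\rceil$. Its mean length is at most
$H_r+2$. The word $x|s$ can be computed from $s$, the code words of the first
$\lceil s/(r\log a)\rceil$ blocks of $r$ base-$a$ digits of $x$, and $O(1)$
further bits. Since $\nu_0$ is $T_a$-invariant,
\[
\limsup_s\int D_s\,d\nu_0\le\frac{H_r+2}{r\log a},
\]
and the right side tends to $0$ as $r\to\infty$.
\end{proof}

\subsection{Vanishing sums (due to Evertse)}

For a non-zero integer $x$, let $[x]$ be its largest positive divisor coprime to
$ab$. A vanishing sum is \emph{minimal} if no proper non-empty subsum vanishes.
The next theorem is a consequence of the $p$-adic subspace theorem.

\begin{thm}[{Evertse \cite[Corollary 1]{Ev}}]\label{thm:evertse}
For $r\ge2$ and $0<\eta<1$ there is $c>0$ with the following property. If
$x_1+\dots+x_r=0$ is a minimal vanishing sum of integers and
$\gcd(x_1,\dots,x_r)=1$, then $\prod_k[x_k]\ge c\,(\max_k|x_k|)^{1-\eta}$.
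\end{thm}

\begin{cor}\label{cor:evertse}
Let $\sum_{k=1}^rp_ku_k=0$ be a minimal vanishing sum, where $r\ge2$,
$p_k\in\Z$, and each $u_k$ has the form $a^ib^j$ with $i,j\ge0$. Then
\[
\prod_k|p_k|\ge c\left(\frac{\max_k|p_ku_k|}{\gcd(u_1,\dots,u_r)}\right)^{1-\eta}.
\]
\end{cor}

\begin{proof}
Put $Z=\max_k|p_ku_k|$, $g=\gcd_k(u_k)$, $d=\gcd_k(p_ku_k)$ and
$P=\prod_k(|p_k|/[p_k])$. Comparing valuations at each prime dividing $ab$ shows
that $d/[d]$ divides $gP$. Theorem \ref{thm:evertse}, applied to the integers
$p_ku_k/d$, gives
\[
\prod_k[p_k]\ge c\,[d]^r(Z/d)^{1-\eta}\ge c\,(Z[d]/d)^{1-\eta}
\ge c\,(Z/g)^{1-\eta}P^{-1}.\qedhere
\]
\end{proof}

\subsection{Triangles and independent sets}

A \emph{triangle} is a set
\[
\Delta(\alpha,\beta,h)=\{z\in\Z^2:z_1\ge\alpha,\ z_2\ge\beta,\ z_1+z_2<h\},
\qquad\alpha,\beta,h\in\Z.
\]
Its \emph{corner} is $(\alpha,\beta)$ and its \emph{size} is
$\sigma=(h-\alpha-\beta)_+$. It meets exactly $\sigma$ rows and $\sigma$
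columns. The intersection of two triangles is a triangle. If $T$ and $T'$ meet,
and $T\vee T'$ is the smallest triangle containing both, then
\begin{equation}\label{eq:modular}
\sigma(T\vee T')+\sigma(T\cap T')=\sigma(T)+\sigma(T').
\end{equation}
A finite set $F\subset\Z^2$ is \emph{independent} if $|F\cap T|\le\sigma(T)$ for
every triangle $T$. A \emph{basis} of $T$ is an independent subset of $T$ with
$\sigma(T)$ elements. The bottom row of $T$ is an example. The independent sets
form a matroid \cite{AB}. We prove the form of this fact that we need.

\begin{lem}\label{lem:rank}
Let $W$ be a subset of a triangle $\Delta$, and let $F$ be a maximal independent
subset of $W$. Then $W$ is covered by disjoint triangles $T_i\subset\Delta$ such
that $F\cap T_i$ is a basis of $T_i$. The number
$\rk(W):=|F|=\sum_i\sigma(T_i)$ does not depend on $F$, and
\[
\rk(W\cap T)\le\sum_i\sigma(T_i\cap T)\quad\text{for every triangle }T.
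\]
\end{lem}

\begin{proof}
Call a non-empty triangle $T$ \emph{tight} if $|F\cap T|=\sigma(T)$. Such a $T$
lies in $\Delta$, because $\sigma(T)=|F\cap T\cap\Delta|\le\sigma(T\cap\Delta)$.
Each point of $F$ is a tight triangle of size $1$. Each point of $W\setminus F$
lies in a tight triangle, by maximality. If two tight triangles $T,T'$ meet,
then by \eqref{eq:modular}
\[
|F\cap(T\vee T')|\ge\sigma(T)+\sigma(T')-\sigma(T\cap T')=\sigma(T\vee T'),
\]
so $T\vee T'$ is tight. Hence the maximal tight triangles $T_i$ are disjoint and
cover $W$. Any independent subset of $W\cap T$ has at most $\sigma(T_i\cap T)$
points in $T_i$. This gives the last inequality, and with $T=\Delta$ it shows
that no independent subset of $W$ is larger than $F$.
\end{proof}

A triangle of size $2n$ with corner $z$ has three disjoint \emph{children}
$\Delta^1,\Delta^2,\Delta^3$. These are the triangles of size $n$ with corners
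$z$, $z+(n,0)$ and $z+(0,n)$. Starting from a triangle of size $2^m$ and taking
children $m$ times gives $3^m$ points, its \emph{leaves}. They form a discrete
Sierpi\'nski gasket and include the bottom row.

\begin{lem}\label{lem:children}
Let $W\subset\Z^2$ and $f(\Delta)=\rk(W\cap\Delta)/\sigma(\Delta)$. If $\Delta$
has size $2n>0$, then
\[
f(\Delta)-\frac13\sum_{k=1}^3f(\Delta^k)\ge\frac13\min\{f(\Delta),1-f(\Delta)\}.
\]
In particular, if $\sigma(\Delta)$ is a power of $2$, then the proportion of the
leaves of $\Delta$ that lie in $W$ is at most $f(\Delta)$.
\end{lem}

\begin{proof}
We may assume $\Delta=\Delta(0,0,2n)$. A non-empty triangle $T\subset\Delta$ has
the form $\Delta(\alpha,\beta,2n-\gamma)$ with $\alpha,\beta,\gamma\ge0$, and
its size is $\sigma=2n-\alpha-\beta-\gamma$. Its intersections with the children
have sizes at most $\sigma$, and respectively at most
\[
(n-\alpha-\beta)_+,\qquad(n-\beta-\gamma)_+,\qquad(n-\alpha-\gamma)_+.
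\]
If all three sizes are positive, their sum is at most $2\sigma-n$. Otherwise it
is at most $\sigma$. So it is always at most $\sigma+(\sigma-n)_+$. Sum this
over the triangles given by Lemma \ref{lem:rank} for $W\cap\Delta$. With
$r=\rk(W\cap\Delta)$ we get
\[
\sum_k\rk(W\cap\Delta^k)\le r+(r-n)_+.
\]
Dividing by $3n$ gives the first claim. The second follows by induction on the
size.
\end{proof}

Now let $\sigma(\Delta)$ be a power of $2$, and let $X$ be a function from the
leaves of $\Delta$ to $[0,2]$. Run through the leaves in increasing order of
$X$, and keep each one that preserves independence. The result is a basis of
$\Delta$, which we call a \emph{greedy basis}. Let $G(\Delta)$ be the mean of
$X$ over it.

\begin{lem}\label{lem:greedy}
$G(\Delta)$ does not depend on how ties are broken. If $\sigma(\Delta)=2^m\ge2$
and $\varphi$ is non-decreasing and $1$-Lipschitz, then
\[
\varphi(G(\Delta))\le3^{-m}\sum_{\text{leaves }z}\varphi(X(z))
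+6\Bigl(\frac13\sum_{k=1}^3G(\Delta^k)-G(\Delta)\Bigr).
\]
\end{lem}

\begin{proof}
Let $W_t$ be the set of leaves with $X\le t$, and define $f_t$ from $W_t$ as in
Lemma \ref{lem:children}. A greedy basis $F$ meets $W_t$ in a maximal
independent subset of $W_t$. So $t\mapsto f_t(\Delta)$ is the distribution
function of $X$ on $F$, and $G(\Delta)=\int_0^2(1-f_t(\Delta))\,dt$. The same
formula holds for the children.

Let $t_0$ be a median of $X$ on $F$, and let $V$ be the mean of $|X-t_0|$ on
$F$. By Lemma \ref{lem:children},
\[
V=\int_0^2\min\{f_t(\Delta),1-f_t(\Delta)\}\,dt
\le3\Bigl(\frac13\sum_kG(\Delta^k)-G(\Delta)\Bigr).
\]
Both $\varphi(G(\Delta))$ and the mean of $\varphi(X)$ on $F$ are within $V$ of
$\varphi(t_0)$. Finally, $f_t(\Delta)$ is at least the proportion of leaves in
$W_t$, for every $t$. Since $\varphi$ is non-decreasing, the mean of
$\varphi(X)$ on $F$ is therefore at most its mean over all the leaves.
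\end{proof}

\section{Proof of Theorem \ref{thm:core}}

For $\ell\ge1$ write $d_\ell=D_{2^\ell}$. Let $A_\ell$ and $B_\ell$ be the
smallest powers of $a$ and of $b$ that are at least $2^{2^\ell}$.

\subsection{Two recovery estimates}

The first estimate is elementary, and its error is summable in $\ell$.

\begin{lem}\label{lem:three}
There are positive numbers $e_\ell=O(\ell2^{-\ell})$ such that, for all $x$ and
all distinct $\omega,\omega'\in\{1,A_\ell,B_\ell\}$,
\[
d_{\ell+1}(x)\le\tfrac12\bigl(d_\ell(\omega x)+d_\ell(\omega'x)\bigr)+e_\ell.
\]
\end{lem}

\begin{proof}
Put $s=2^\ell$, $A=A_\ell$, $B=B_\ell$ and $t=s+c$, where $c$ is a fixed integer
with $2^c>2(a+b)$. By Lemma \ref{lem:decode} it suffices to show that
$\|\omega y\|,\|\omega'y\|\le2^{-t}$ implies $\|y\|\le2^{-2s}$.

For the pair $\{1,A\}$ we have $A\|y\|<1/2$, so $\|y\|=\|Ay\|/A\le2^{-2s}$. The
pair $\{1,B\}$ is the same. For the pair $\{A,B\}$, lift $y$ to $\R$ and let
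$q,q'$ be the integers nearest to $Ay,By$. Then $|Bq-Aq'|\le(A+B)2^{-t}<1$, so
$Bq=Aq'$. By coprimality $A$ divides $q$, and $\|y\|\le|y-q/A|\le2^{-2s}$.
\end{proof}

For the second estimate fix $m$, and put $s=2^\ell$. If $z\in\Delta(0,0,2^m)$
has coordinates $z_1=\sum_{i<m}\xi_i2^i$ and $z_2=\sum_{i<m}\zeta_i2^i$ in
binary, set
\begin{equation}\label{eq:uz}
u_z=\prod_{i<m}A_{\ell+i}^{\xi_i}\cdot\prod_{i<m}B_{\ell+i}^{\zeta_i}.
\end{equation}
The first product is a power of $a$ of size $2^{z_1s+O_m(1)}$, and the second is
a power of $b$ of size $2^{z_2s+O_m(1)}$. For large $\ell$ they increase with
$z_1$ and $z_2$. So if $\Delta(\alpha,\beta,h)$ is the smallest triangle
containing a non-empty set $F\subset\Delta(0,0,2^m)$, then
\begin{equation}\label{eq:gcd}
\gcd_{z\in F}u_z=u_{(\alpha,\beta)}=2^{(\alpha+\beta)s+O_m(1)},\qquad
\max_{z\in F}u_z=2^{(h-1)s+O_m(1)}.
\end{equation}

\begin{prop}\label{prop:basis}
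Given $m$ and $0<\delta\le1$, the following holds for all large $\ell$. Let
$T'\subset T\subset\Delta(0,0,2^m)$ be non-empty triangles, let $z'$ be the
corner of $T'$, and let $F$ be a basis of $T$. Then for all $x$,
\[
C_{\sigma(T')s}(u_{z'}x)\le s\sum_{z\in F}d_\ell(u_zx)+\delta s.
\]
\end{prop}

\begin{proof}
Implied constants depend on $m$ and $\delta$, but not on $\ell$. Put
$n=\sigma(T)$ and $\gamma=\delta4^{-m-1}$. Since $F$ is independent and $|F|=n$,
the smallest triangle containing $F$ is $T$. Consider the lattice of relations
\[
\Lambda=\Bigl\{p\in\Z^F:\sum_{z\in F}p_zu_z=0\Bigr\}.
\]

\emph{Step 1: there are no short relations.} Suppose that $0\ne p\in\Lambda$ and
$\max_z|p_z|\le2^{(1-\gamma)s}$. Choose a minimal vanishing subsum of non-zero
terms, indexed by $F'\subset F$, and put $r=|F'|\ge2$. Let $g'=\gcd_{F'}u_z$ and
\[
H=\log\bigl(\max_{F'}|p_zu_z|/g'\bigr)\le ns+O(1).
\]
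By independence, the smallest triangle containing $F'$ has size at least $r$. By
\eqref{eq:gcd}, some $z\in F'$ has $\log(u_z/g')\ge(r-1)s-O(1)$. For this $z$ we
get $\log|p_z|\le H-(r-1)s+O(1)$. Each of the other $r-1$ coefficients has
logarithm at most $(1-\gamma)s$. Hence
\[
\sum_{z\in F'}\log|p_z|\le H-\gamma s+O(1).
\]
Corollary \ref{cor:evertse} with $\eta=\gamma/(2n)$ bounds the same sum from
below by $H-\gamma s/2-O(1)$. This is a contradiction for large $\ell$.

\emph{Step 2: there are enough relations of moderate length.} Suppose $n\ge2$.
The lattice $\Lambda$ has rank $n-1$. Its covolume is the Euclidean norm of the
primitive vector $(u_z/g)_{z\in F}$, where $g=\gcd_Fu_z$. By \eqref{eq:gcd} this
is $O(2^{(n-1)s})$. By Step 1 each successive minimum is at least
$2^{(1-\gamma)s}$. Minkowski's second theorem now gives $n-1$ linearly
independent vectors in $\Lambda$ of norm $O(2^{s+n\gamma s})$.

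\emph{Step 3: recovery.} Put $t=s+\lceil2n\gamma s\rceil$. Suppose that $y\in\R$
and $|u_zy-q_z|\le2^{-t}$ with $q_z\in\Z$, for all $z\in F$. For each vector $p$
from Step 2,
\[
\sum_zp_zq_z=\sum_zp_z(q_z-u_zy)=O(2^{-n\gamma s}).
\]
The left side is an integer, so it vanishes for large $\ell$. Hence
$(q_z)=\xi\cdot(u_z)$ for some $\xi\in\R$. When $n=1$ this conclusion is
trivial. It follows that $g\xi\in\Z$ and $|y-\xi|\le2^{-s}/\max_Fu_z$.

Write $T=\Delta(\alpha,\beta,h)$. Since $T'\subset T$, the number $g$ divides
$u_{z'}$, and $z'_1+z'_2\le h-\sigma(T')$. By \eqref{eq:gcd},
\[
\|u_{z'}y\|\le\frac{2^{-s}u_{z'}}{\max_Fu_z}=O\bigl(2^{-\sigma(T')s}\bigr).
\]
Lemma \ref{lem:decode} gives the required inequality with the error
$n(t-s)+O(\log s)\le\delta s/2+O(\log s)$, which is at most $\delta s$ for large
$\ell$.
\end{proof}

\subsection{A random descent through the scales}

Let $M$ be an integer and let $x_M$ be a random point of $\T$ with an arbitrary
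law. For $\ell=M-1,\dots,1$ put
\[
x_\ell=\omega_\ell x_{\ell+1},
\]
where the $\omega_\ell$ are uniform in $\{1,A_\ell,B_\ell\}$ and independent of
each other and of $x_M$.

We will use the following description of $m$ steps of this process. Given
$x_{\ell+m}=x$, the choices $\omega_{\ell+m-1},\dots,\omega_\ell$ correspond to
triangles
\[
\Delta(0,0,2^m)=Q_m\supset Q_{m-1}\supset\dots\supset Q_0,
\]
each a uniformly chosen child of the previous one. If $z$ is the corner of
$Q_j$, then $x_{\ell+j}=u_zx$ in the notation of \eqref{eq:uz}.

The next lemma spreads a lower bound at one scale to any bounded number of
scales below it. It matters that $\theta$ does not depend on $j$.

\begin{lem}\label{lem:top}
Let $0<\varepsilon\le1$, $k\ge1$, $j\ge0$ and $\theta=\varepsilon2^{-k}/6$. If
$L$ is large in terms of $\varepsilon,k,j$, and $M=L+k$, then
\[
\Prob\bigl(d_L(x_L)\ge\varepsilon\ \text{ and }\ d_{L-j}(x_{L-j})\le3\theta\bigr)
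\le3(2/3)^k.
\]
\end{lem}

\begin{proof}
Put $\ell=L-j$, $m=k+j$, $s=2^\ell$ and $n=2^j$, and condition on $x_M=x$. Let
$W$ be the set of leaves $z$ of $Q_m$ with $d_\ell(u_zx)\le3\theta$. Let $T_i$
be triangles covering $W$ as in Lemma \ref{lem:rank}. Each has a basis inside
$W$, and $\sum_i\sigma(T_i)\le2^kn$.

If $Q_j\subset T_i$ for some $i$, then Proposition \ref{prop:basis} with
$\delta=\varepsilon/4$ gives
\[
C_{ns}(x_L)\le3\theta\,2^kns+\varepsilon s/4<\varepsilon ns,
\]
so $d_L(x_L)<\varepsilon$. Thus on the event in question, $Q_j$ lies in no $T_i$
and $Q_0\subset W$. By Lemmas \ref{lem:children} and \ref{lem:rank},
\[
\Prob(Q_0\subset W\mid Q_j)\le\frac1n\sum_i\sigma(T_i\cap Q_j).
\]
So the probability of the event is at most
\begin{equation}\label{eq:boundary}
\frac1{3^kn}\sum_i\sum_{Q\not\subset T_i}\sigma(T_i\cap Q),
\end{equation}
where $Q$ runs over the $3^k$ possible values of $Q_j$.

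Each such $Q=\Delta(\alpha,\beta,h)$ has size $n$, and $\alpha,\beta,h$ are
multiples of $n$. If $Q$ meets $T=\Delta(\alpha',\beta',h')$ and is not
contained in it, then
\[
\alpha<\alpha'<\alpha+n,\qquad\text{or}\qquad\beta<\beta'<\beta+n,
\qquad\text{or}\qquad h-n<h'<h.
\]
For fixed $T$, each alternative determines one parameter of $Q$. The triangles
$Q$ with a given $\alpha$, or with a given $h$, occupy disjoint sets of rows.
Those with a given $\beta$ occupy disjoint sets of columns. So each alternative
contributes at most $\sigma(T)$ to $\sum_Q\sigma(T\cap Q)$. Therefore
\eqref{eq:boundary} is at most $3\cdot2^kn/(3^kn)$.
\end{proof}

We now come to the main estimate. Set
\[
c_\ell=\sum_{i\ge\ell}e_i,\qquad Y_\ell=d_\ell(x_\ell)+c_\ell.
\]
Then $c_\ell$ decreases to $0$, and $0\le Y_\ell\le2$ for large $\ell$. By Lemma
\ref{lem:three}, $Y_{\ell+1}$ is at most the mean of any two of the three values
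that $Y_\ell$ can take given $x_{\ell+1}$. In particular,
$\E(Y_\ell\mid x_{\ell+1})\ge Y_{\ell+1}$.

More is true. Let $t_1\le t_2\le t_3$ be the three possible values of
$Y_\ell-Y_{\ell+1}$, so that $t_1+t_2\ge0$. If $t_1<0$, then $t_2,t_3\ge|t_1|$,
and $\sum t_k\ge|t_1|$. In every case $\sum|t_k|\le3\sum t_k$. Summing over
consecutive scales gives
\begin{equation}\label{eq:bv}
\E|Y_\ell-Y_{\ell+m}|\le3(\E Y_\ell-\E Y_{\ell+m}).
\end{equation}

\begin{prop}\label{prop:descent}
Let $\varphi\in C^2[0,2]$ be non-decreasing and $1$-Lipschitz, and let $m\ge1$.
There is $\ell_*=\ell_*(\varphi,m)$ such that, whenever $\ell_0\ge\ell_*$ and
$\ell_0+m\le L\le M$,
\[
\max_{\ell_0\le\ell<\ell_0+m}\E\varphi(Y_\ell)\ \ge\
\min_{L-m<\ell\le L}\E\varphi(Y_\ell)-\frac{28}m.
\]
\end{prop}

\begin{proof}
Let $K=1+\max|\varphi''|$, and choose $0<\delta\le1$ so small that
\begin{equation}\label{eq:delta}
6\cdot3^m\sqrt{m(m+6)K\delta}\le1.
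\end{equation}
Take $\ell_*$ so that $c_\ell\le1$ and Proposition \ref{prop:basis} holds, with
these $m$ and $\delta$, for all $\ell\ge\ell_*$.

Fix $\ell_0\le\ell\le L-m$, and write $\E'$ for expectation given
$x_{\ell+m}=x$. For a leaf $z$ of $Q_m$ put $X(z)=d_\ell(u_zx)+c_\ell$. This is
the value of $Y_\ell$ when $Q_0=\{z\}$. Put
\[
S=\sum_{j=1}^m\E'\bigl(\varphi(Y_{\ell+j})-\varphi(Y_\ell)\bigr),\qquad
J=\E'Y_\ell-Y_{\ell+m}\ge0,\qquad w=\max X-\min X.
\]
We bound $S$ in two ways.

First, apply Proposition \ref{prop:basis} to a greedy basis of $T=T'=Q_j$. Since
$c_{\ell+j}\le c_\ell$, it gives
\begin{equation}\label{eq:YG}
Y_{\ell+j}\le G(Q_j)+\delta.
\end{equation}
By Lemma \ref{lem:greedy},
\[
\varphi(Y_{\ell+j})\le\E'\bigl(\varphi(Y_\ell)\mid Q_j\bigr)
+6\Bigl(\E'\bigl(G(Q_{j-1})\mid Q_j\bigr)-G(Q_j)\Bigr)+\delta.
\]
Take $\E'$ and sum over $1\le j\le m$. The terms involving $G$ telescope, and
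$G(Q_0)=Y_\ell$. Using \eqref{eq:YG} once more with $j=m$, we obtain
\begin{equation}\label{eq:first}
S\le6\bigl(\E'Y_\ell-G(Q_m)\bigr)+m\delta\le6J+(m+6)\delta.
\end{equation}

Second, $Y_{\ell+j}\le\E'(Y_\ell\mid Q_j)$. By monotonicity of $\varphi$ and
Taylor's formula,
\[
\varphi(Y_{\ell+j})\le\varphi\bigl(\E'(Y_\ell\mid Q_j)\bigr)
\le\E'\bigl(\varphi(Y_\ell)\mid Q_j\bigr)+Kw^2.
\]
Hence
\begin{equation}\label{eq:second}
S\le mKw^2.
\end{equation}

Since $J\ge0$, the bounds \eqref{eq:first} and \eqref{eq:second} together give
\[
S\le6J+\min\{(m+6)\delta,\,mKw^2\}\le6J+w\sqrt{m(m+6)K\delta}.
\]
Each leaf has conditional probability $3^{-m}$, so
$w\le2\cdot3^m\,\E'|Y_\ell-Y_{\ell+m}|$. By \eqref{eq:bv},
$\E w\le6\cdot3^m\,\E J$. So \eqref{eq:delta} yields $\E S\le7\,\E J$. Writing
$\Phi_\ell=\E\varphi(Y_\ell)$, this says
\[
\sum_{j=1}^m(\Phi_{\ell+j}-\Phi_\ell)\le7\,(\E Y_\ell-\E Y_{\ell+m}).
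\]
No additive error remains, so we may sum over $\ell_0\le\ell\le L-m$. The right
side telescopes to at most $14m$. The left side becomes
\[
\sum_{j=1}^m\Bigl(\sum_{\ell=L-m+1}^{L-m+j}\Phi_\ell
-\sum_{\ell=\ell_0}^{\ell_0+j-1}\Phi_\ell\Bigr)
\ge\frac{m(m+1)}2\Bigl(\min_{L-m<\ell\le L}\Phi_\ell
-\max_{\ell_0\le\ell<\ell_0+m}\Phi_\ell\Bigr).
\]
The proposition follows.
\end{proof}

\subsection{End of the proof}

The limit $\nu$ is invariant, because $T_a$ and $T_b$ are continuous. Passing to
a subsequence, we may assume that $\nu_i\{D_{n_i}\ge\varepsilon\}\to p$. Choose
$L_i$ with $n_i\le2^{L_i}<2n_i$. For large $i$, the inequality
$D_{n_i}(x)\ge\varepsilon$ implies $d_{L_i}(x)\ge\varepsilon':=\varepsilon/3$.

Fix $\eta>0$ and make the following choices, in order.
\begin{itemize}
\item Choose $k$ with $3(2/3)^k\le\eta$, and put $\theta=\varepsilon'2^{-k}/6$.
\item Choose a non-decreasing $1$-Lipschitz $\varphi\in C^2[0,2]$ equal to $0$
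on $[0,\theta]$ and to $\theta$ on $[3\theta,2]$.
\item Choose $m$ with $28/m\le\eta\theta$.
\item Let $\ell_0\ge\ell_*(\varphi,m)$ be any integer with
$c_{\ell_0}\le\theta/2$.
\end{itemize}
Run the descent from $M=L_i+k$, with $x_M$ distributed according to $\nu_i$.
Each $x_\ell$ equals $a^\alpha b^\beta x_M$, where $\alpha,\beta=O_k(n_i)$ are
independent of $x_M$. By the almost invariance of $\nu_i$, the law of $x_\ell$
is within $o(1)$ of $\nu_i$ in total variation as $i\to\infty$, uniformly in
$\ell$.

By Lemma \ref{lem:top}, applied with $\varepsilon'$ and each $0\le j<m$,
\[
\E\varphi(Y_\ell)\ge\theta\,\Prob\bigl(d_\ell(x_\ell)>3\theta\bigr)
\ge\theta\,(p-\eta-o(1))\qquad(L_i-m<\ell\le L_i).
\]
By Proposition \ref{prop:descent}, some $\ell\in[\ell_0,\ell_0+m)$ satisfies
$\Prob(Y_\ell>\theta)\ge p-2\eta-o(1)$. One value of $\ell$ occurs for
infinitely many $i$, and for it
\[
\limsup_i\nu_i\{d_\ell\ge\theta/2\}\ge p-2\eta.
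\]
If $\ell_0$ is large, the closure of $\{d_\ell\ge\theta/2\}$ lies in
$\{d_\ell\ge\theta/4\}$. Weak-$*$ convergence then gives
$\nu\{d_\ell\ge\theta/4\}\ge p-2\eta$.

Now $\theta$ does not depend on $\ell_0$, which can be arbitrarily large. So
Lemma \ref{lem:bottom} gives $\nu\ge(p-2\eta)\lambda$. Letting $\eta\to0$ proves
Theorem \ref{thm:core}.\qed

\section{Proof of Theorem \ref{thm:main} and its corollaries}

For $0<\varepsilon\le1$ let $E_n^\varepsilon=\{D_n<\varepsilon\}$. By (C1) this
is a union of at most $2^{\varepsilon n+1}$ $n$-arcs. We claim that there is
$n(\varepsilon)$ such that
\begin{equation}\label{eq:uniform}
\mu(I)\ge\bigl(1-\mu(E_n^\varepsilon)\bigr)\lambda(I)-\varepsilon
\end{equation}
for all $n\ge n(\varepsilon)$, all invariant $\mu$ and all arcs $I$.

Otherwise there are counterexamples $(n_i,\mu_i,I_i)$ with $n_i\to\infty$. Pass
to a subsequence along which $\mu_i\to\nu$,
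$1-\mu_i(E_{n_i}^\varepsilon)\to p$, and the left endpoints and lengths of the
$I_i$ converge to those of an arc $I$. Theorem \ref{thm:core} gives
$\nu\ge p\lambda$. An open arc $I'$ whose closure avoids the endpoints of $I$
and lies in $I$ is contained in $I_i$ for large $i$. Thus
$\liminf\mu_i(I_i)\ge\nu(I')\ge p\lambda(I')$. It follows that
$\liminf\mu_i(I_i)\ge p\lambda(I)$, which contradicts the failure of
\eqref{eq:uniform}.

Choose $\varepsilon'_n\to0$ so slowly that $n\ge n(\varepsilon'_n)$ for all $n$.
This is possible since we may take $n(1)=1$. Then
$E_n=E_n^{\varepsilon'_n}$ and $\varepsilon_n=\varepsilon'_n+1/n$ satisfy the
first assertion of the theorem. Applying it to $I$ and to the complementary arc
gives the bound on the discrepancy.\qed

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
If $\mu(E_n)\le1-\eta$ for infinitely many $n$, then
$\mu(I)\ge\eta\lambda(I)$ for every arc $I$. So $\mu\ge\eta\lambda$, and $\mu$
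is not singular. For the second assertion, note that
$N_\mu(n,\eta)>2^{\varepsilon_nn}$ implies $\mu(E_n)<1-\eta$, and that an
ergodic measure other than $\lambda$ is singular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equi}]
Take $n=\lceil\log(1/r_i)\rceil$. Then
$\disc(\mu_i)\le2^{\varepsilon_nn}r_i^\rho+\varepsilon_n$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
Take $n=\lceil2\log Q\rceil$. An $n$-arc contains at most one rational with
denominator at most $Q$. Let $Q$ be so large that $\varepsilon_n\le\eta/2$. If
the uniform measure on a periodic orbit $O$ has discrepancy greater than $\eta$,
then Theorem \ref{thm:main} gives $|O\cap E_n|\ge\eta|O|/2$. Distinct periodic
orbits are disjoint, and all the points of one orbit have the same denominator.
So the orbits in question contain at most
$(2/\eta)2^{\varepsilon_nn}=Q^{o(1)}$ points in total.
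\end{proof}

\section{Proof of Theorem \ref{thm:pointwise}}

We first show that for $\mu$-a.e.\ $x$ and every integer $q\ge1$,
\begin{equation}\label{eq:windows}
D_{\lfloor N/q\rfloor}(a^ib^jx)\ge\alpha(x)/4\qquad
\text{for all large $N$ and all }0\le i,j<N.
\end{equation}
Fix $q$ and rationals $0<\alpha<2$ and $r_0>0$. Put
$\tau=\alpha/(16q\log(ab))$ and
\[
Z=\{x:r^{\alpha+\tau}\le\mu(B(x,r))\le r^{\alpha-\tau}\text{ for all }0<r\le r_0\}.
\]
Since $0<\alpha(x)\le1$ almost everywhere, these countably many sets cover
almost every point, for each $q$. On $Z$ we have $\alpha(x)\le2\alpha$.

Let $n=\lfloor N/q\rfloor$ and $u=a^ib^j$ with $0\le i,j<N$. By the lower bound
on $\mu(B(x,r))$, the set $Z$ is covered by $O(u^{\alpha+\tau})$ arcs of length
$1/u$. The implied constants here depend only on $q,\alpha,r_0$. By (C1), the
set $\{x:D_n(ux)<\alpha/2\}$ meets each of these arcs in $O(2^{\alpha n/2})$
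arcs of length at most $2^{-n}/u$. For large $N$, each of the latter arcs that
meets $Z$ has measure $O((2^{-n}/u)^{\alpha-\tau})$. Therefore
\[
\mu\{x\in Z:D_n(ux)<\alpha/2\}
=O\bigl(u^{2\tau}2^{-(\alpha/2-\tau)n}\bigr)=O\bigl(2^{-\alpha N/(8q)}\bigr).
\]
This is summable over $N$ and the $N^2$ choices of $u$. The Borel--Cantelli
lemma proves \eqref{eq:windows}.

Fix $x$ with $0<\alpha(x)\le1$ that satisfies \eqref{eq:windows} for every $q$,
and let $\nu_N$ be the empirical measure in the theorem. Letting $q$ grow slowly
with $N$, we find $n_N\to\infty$ with $n_N=o(N)$ such that
\[
\nu_N\{D_{n_N}\ge\alpha(x)/4\}=1\quad\text{for all large }N.
\]
Also $\|T_a\nu_N-\nu_N\|+\|T_b\nu_N-\nu_N\|=O(1/N)$. By Theorem \ref{thm:core},
every weak-$*$ limit point of $(\nu_N)$ dominates $\lambda$, and so equals
$\lambda$.\qed

\section{Exploring the hypotheses}\label{sec:explore}

\subsection{Zero entropy alone gives no rate}

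The first assertion of Corollary \ref{cor:rigid} fails for $T_a$ alone, whatever
the sequence $\varepsilon_n\to0$ and the sets $E_n$ are. Indeed, the
$T_a$-invariant measures with $\mu(\overline{E_n})<1/2$ for infinitely many $n$
form a $G_\delta$ set. By the Shannon--McMillan--Breiman theorem it contains
every $T_a$-ergodic measure of positive entropy, so it is dense. The
$T_a$-ergodic measures of zero entropy are also residual \cite{Si}. Thus a
generic $T_a$-invariant measure has zero entropy and satisfies
$\liminf\mu(E_n)<1$.

\subsection{The Diophantine input}

Bugeaud, Corvaja and Zannier \cite{BCZ} used the subspace theorem to prove that
$\gcd(a^n-1,b^n-1)=2^{o(n)}$. Corollary \ref{cor:equi} implies this. Suppose
that $q=\gcd(a^n-1,b^n-1)\ge2^{\delta n}$ for infinitely many $n$. Let $\mu_n$
be the law of $a^ib^jt/q$, where $0\le i,j<n$ and $1\le t\le\sqrt q$ are
independent uniform integers. This measure is invariant, and its atoms have mass
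at most $1/\lfloor\sqrt q\rfloor$. So \eqref{eq:frostman} holds for large $n$
with radius $1/(2q)$ and $\rho=1/3$. But $a^ib^j\le q^{1/4}$ with probability
bounded below in terms of $\delta$, and then $\|a^ib^jt/q\|\le q^{-1/4}$. So
every limit of these measures has an atom at $0$, contrary to Corollary
\ref{cor:equi}. An effective bound for $\varepsilon_n$ would therefore make the
theorem of \cite{BCZ} effective for coprime $a,b$.

\subsection{Positive lower dimension is not enough}

In Theorem \ref{thm:pointwise} the limit defining $\alpha(x)$ cannot be replaced
by a lower limit. Take $n_{k+1}/n_k\to\infty$. Let the base-$a$ digits of $x$
vanish in the positions $n_k<i\le2n_k$, and let the other digits be independent
and uniform. The resulting measure has lower local dimension $1/2$ almost
everywhere. If $n_k\le i\le3n_k/2$ and $b^j\le a^{n_k/4}$, then
$\|a^ib^jx\|\le a^{-n_k/4}$. These pairs form a fixed positive proportion of
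$[0,2n_k)^2$, so no such orbit equidistributes. In fact, the set of $x$ whose
empirical measures do not converge has full Hausdorff dimension \cite{Us}.

\begin{thebibliography}{99}

\bibitem{AB} F.~Ardila and S.~Billey, \emph{Flag arrangements and triangulations
of products of simplices}, Adv. Math. 214 (2007), 495--524.

\bibitem{Bo} J.~Bourgain, \emph{Exponential sum estimates over subgroups of
$\Z_q^*$, $q$ arbitrary}, J. Anal. Math. 97 (2005), 317--355.

\bibitem{BGK} J.~Bourgain, A.~Glibichuk and S.~Konyagin, \emph{Estimates for the
number of sums and products and for exponential sums in fields of prime order},
J. London Math. Soc. 73 (2006), 380--398.

\bibitem{BLMV} J.~Bourgain, E.~Lindenstrauss, P.~Michel and A.~Venkatesh,
\emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam.
Systems 29 (2009), 1705--1722.

\bibitem{Br} A.~A.~Brudno, \emph{Entropy and the complexity of the trajectories
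of a dynamical system}, Trudy Moskov. Mat. Obshch. 44 (1982), 124--149.

\bibitem{BCZ} Y.~Bugeaud, P.~Corvaja and U.~Zannier, \emph{An upper bound for
the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003), 79--84.

\bibitem{BJ} P.~Burton and K.~Juschenko, \emph{Rudolph--Johnson without
dynamics: endomorphic rigidity on the circle}, arXiv:2610.07317.

\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, P.~Michel and A.~Venkatesh,
\emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math.
J. 148 (2009), 119--174.

\bibitem{Ev} J.-H.~Evertse, \emph{On sums of $S$-units and linear recurrences},
Compositio Math. 53 (1984), 225--244.

\bibitem{Fi} N.~Fishbein, \emph{Some measure rigidity and equidistribution
results for $\beta$-maps}, arXiv:2303.10609.

\bibitem{Fu} H.~Furstenberg, \emph{Disjointness in ergodic theory, minimal sets,
and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967),
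1--49.

\bibitem{Hoc} M.~Hochman, \emph{Dense $\times b$-orbits from
$\times a$-invariant sets and measures, in zero entropy}, arXiv:2609.21481.

\bibitem{HS} M.~Hochman and P.~Shmerkin, \emph{Equidistribution from fractal
measures}, Invent. Math. 202 (2015), 427--479.

\bibitem{Ho} B.~Host, \emph{Nombres normaux, entropie, translations}, Israel J.
Math. 91 (1995), 419--428.

\bibitem{Jo} A.~Johnson, \emph{Measures on the circle invariant under
multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math.
77 (1992), 211--240.

\bibitem{KT} A.~Katok and J.-P.~Thouvenot, \emph{Slow entropy type invariants
and smooth realization of commuting measure-preserving transformations}, Ann.
Inst. H. Poincar\'e Probab. Statist. 33 (1997), 323--338.

\bibitem{Le} F.~Ledrappier, \emph{Un champ markovien peut \^etre d'entropie
nulle et m\'elangeant}, C. R. Acad. Sci. Paris 287 (1978), A561--A563.

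\bibitem{LV} M.~Li and P.~Vit\'anyi, \emph{An Introduction to Kolmogorov
Complexity and Its Applications}, 3rd ed., Springer, 2008.

\bibitem{LL} J.~H.~Lutz and N.~Lutz, \emph{Algorithmic information, plane Kakeya
sets, and conditional dimension}, ACM Trans. Comput. Theory 10 (2018),
Article 7.

\bibitem{Ru} D.~Rudolph, \emph{$\times2$ and $\times3$ invariant measures and
entropy}, Ergodic Theory Dynam. Systems 10 (1990), 395--406.

\bibitem{SW} K.~Schmidt and T.~Ward, \emph{Mixing automorphisms of compact
groups and a theorem of Schlickewei}, Invent. Math. 111 (1993), 69--76.

\bibitem{Si} K.~Sigmund, \emph{On dynamical systems with the specification
property}, Trans. Amer. Math. Soc. 190 (1974), 285--299.

\bibitem{Us} S.~Usuki, \emph{$\times a$ and $\times b$ empirical measures, the
irregular set and entropy}, Ergodic Theory Dynam. Systems 44 (2024).

\end{thebibliography}

\end{document}
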